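\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Lk}{\mathcal{L}}

\title{Self-shrinkers of finite index in $\R^4$ near infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a properly embedded self-shrinker in $\R^4$ of finite index, translated along any ray of its asymptotic cone, subconverges smoothly and with multiplicity one to the product of a line and a smooth self-shrinker in $\R^3$. Apart from finitely many rays, the limit is a hyperplane or a round cylinder.
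\end{abstract}
\maketitle

\section{Introduction}\label{Intro}
A \emph{self-shrinker in $\R^{n+1}$} is a smooth properly embedded hypersurface $\Sigma$, without boundary, whose mean curvature vector $\HH=-H\nn$ satisfies
\begin{equation}\label{ShrinkerEqn}
\HH+\tfrac12x^\perp=0 .
\end{equation}
Equivalently, $\sqrt{-t}\,\Sigma$ is a mean curvature flow. Such flows model singularities \cite{Hu}. Put $f=|x|^2/4$ and $\Delta_f=\Delta-\nabla f\cdot\nabla$. Self-shrinkers are the critical points of the Gaussian area $\int_\Sigma\ee^{-f}$, whose second variation is
$$
-\int_\Sigma\psi\,L\psi\,\ee^{-f},\qquad L=\Delta_f+|A|^2+\tfrac12 .
$$
The \emph{index} of $\Sigma$ is the index of this quadratic form on $C_c^\infty(\Sigma)$.

Confirming a conjecture of Ilmanen \cite{IlLec}, L. Wang \cite{Wa} proved that the ends of a self-shrinker in $\R^3$ of finite topology are smoothly conical or cylindrical. In $\R^3$, finite topology is equivalent to finite index (Remark \ref{MainRem}). In this paper we determine the asymptotic structure of self-shrinkers of finite index in $\R^4$.

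For a unit vector $\vv$ let
$$
\Theta(\vv)=\lim_{\tau\to+\infty}(4\pi)^{-n/2}\int_\Sigma\ee^{-|x-\tau\vv|^2/4}
$$
be the Gaussian density of $\sqrt{-t}\,\Sigma$ at $(\vv,0)$, and let $\R_\vv$ be the line spanned by $\vv$. The set $\Lk=\{\Theta\ge1\}$ is compact. As $\tau\to+\infty$, $\tau^{-1}\Sigma$ converges locally in the Hausdorff metric to the cone $\mathcal C$ over $\Lk$ \cite[Proposition 2.2]{Wa}.

\begin{thm}\label{MainThm}
Let $\Sigma$ be a self-shrinker in $\R^4$ of finite index. There is an integer $g$ for which the following hold.
\begin{enumerate}
\item\label{Limits} Given $\vv\in\Lk$ and $\tau_j\to+\infty$, a subsequence of $\Sigma-\tau_j\vv$ converges in $C^\infty_{loc}(\R^4)$, with multiplicity one, to $\Gamma\times\R_\vv$. Here $\Gamma$ is a self-shrinker in $\vv^\perp\cong\R^3$ of genus at most $g$.
\item\label{Types} For every $\vv\in\Lk$, with at most $g$ exceptions, the surfaces $\Gamma$ that arise in this way are all planes, all round spheres, or all round cylinders.
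\item\label{Cone} The set $\Lk_{\rm sing}=\{\Theta>1\}$ is compact and has Hausdorff dimension at most $1$. It consists exactly of the points of $\Lk$ near which $\Lk$ is not a $C^1$ surface. Away from the origin and the cone over $\Lk_{\rm sing}$, the convergence $\tau^{-1}\Sigma\to\mathcal C$ is smooth and has multiplicity one.
\end{enumerate}
\end{thm}

\begin{cor}\label{MainCor}
For a noncompact self-shrinker $\Sigma$ in $\R^4$ the following are equivalent:
\begin{enumerate}
\item $\tau^{-1}\Sigma$ converges in $C^\infty_{loc}(\R^4\setminus\{0\})$, with multiplicity one, to a regular cone;
\item $\Sigma$ has finite index and $H\to0$ at infinity;
\item $\Sigma$ has finite index and $\Lk$ is a closed $C^1$ surface.
\end{enumerate}
\end{cor}

\begin{rem}\label{MainRem}
The identity $\Delta_f|x|^2=2n-|x|^2$ gives the well-known inequality
$$
\int_\Sigma|x|^2\psi^2\ee^{-f}\le\int_\Sigma\left(16|\nabla\psi|^2+4n\psi^2\right)\ee^{-f}.
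$$
So a self-shrinker with bounded curvature has finite index. A self-shrinker $\Gamma$ in $\R^3$ of finite genus has finitely many ends \cite{SW}, and hence bounded curvature \cite{Wa}. Conversely, finite index implies finite genus \cite{IRS}. Since $\Gamma\times\R$ also has bounded curvature, every $\Gamma$ of finite genus occurs in item \eqref{Limits}. The dimension bound in item \eqref{Cone} is attained by $\mathbb S^1\times\R^2$.
\end{rem}

The limits in item \eqref{Limits} are the time $-1$ slices of the tangent flows to $\sqrt{-t}\,\Sigma$ at $(\vv,0)$. Thus Theorem \ref{MainThm} establishes smoothness and multiplicity one of the tangent flows for this class of flows in $\R^4$. For flows of closed embedded surfaces, smoothness at the first singular time is due to Ilmanen \cite{IlSing}, and multiplicity one to Bamler and Kleiner \cite{BK}. In higher dimensions multiplicity one has been obtained under mean convexity \cite{WhSize} or integral curvature bounds \cite{HW}. Elsewhere it is enforced by an entropy bound or assumed; cf. \cite{CMS}. We make none of these assumptions.

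The spherical slices $\Sigma\cap\partial B_r$ move, as $r$ increases and after rescaling, approximately by mean curvature. In \cite{Wa} they are curves. Here they are surfaces, which may have nearby sheets joined by small necks, so we meet the difficulty overcome in \cite{BK}. The theorem of \cite{BK} does not apply, because the slices do not solve the flow equation. More seriously, their genus may increase at critical points of $|x|$, and the number of these is not controlled by the topology of $\Sigma$.

Several questions remain open. We prove nothing about Ilmanen's conjecture \cite{IlLec} that a self-shrinker in $\R^3$ with a cylindrical end is a cylinder. We do not know whether finite index can be replaced by finite topology in Theorem \ref{MainThm}, or whether $\Gamma$ is independent of the sequence along the exceptional rays. Our use of the Gauss--Bonnet theorem confines the proof to $\R^4$.

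We now outline the proof. The first step shows that topology created far from the origin is destroyed again very quickly. Write $\Sigma_a=\Sigma\cap\{f<a\}$. All homology and cohomology is taken with $\mathbb Z_2$ coefficients.

\begin{thm}\label{TopThm}
Let $\Sigma$ be a self-shrinker in $\R^4$ of finite index. There are constants $g$ and $K$ such that, for all large $a$, the map $H_1(\Sigma_a)\to H_1(\Sigma_{a+K\log a})$ has rank at most $g$.
\end{thm}

The proof is a quantitative version, on double covers, of the familiar use of Bochner's formula on stable hypersurfaces; cf. \cite{CSZ,IRS}. Short-lived handles can be counted by the quantity
$$
D(\tau)=\tau^2\int_\Sigma(\vv\cdot\nn)^2\,\ee^{-|x-\tau\vv|^2/4},
$$
which is the dissipation in Huisken's monotonicity formula. Applying the Gauss--Bonnet theorem to randomly perturbed slices then gives the following estimate.

\begin{thm}\label{CurvThm}
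Let $\Sigma$ be a self-shrinker in $\R^4$ of finite index. There is a constant $C$ such that, for all unit vectors $\vv$ and all $\tau\ge1$,
$$
\int_\Sigma|A|^2\,\ee^{-|x-\tau\vv|^2/4}\le C+C\,D(\tau)\log\tau .
$$
\end{thm}

In Section \ref{MinSec} we deduce that \emph{some} limit along each ray is smooth and has multiplicity one. Two ideas there come from \cite{BK}: the logarithm of the distance between sheets is a supersolution of the heat equation, and each neck disturbs this by an arbitrarily small amount. We implement them through a pointwise minimum principle, in which the errors are absorbed by Gaussian potentials. In Section \ref{ProofSec} we pass from one limit to all limits by a connectedness argument. Its openness step rests on Wang's theorem.

\section{Topology of large sublevel sets}
In Sections 2--4, $\Sigma$ is a self-shrinker in $\R^4$ of finite index that is not a hyperplane. Unless stated otherwise, the positive constants $C$ and $c$ depend only on $\Sigma$.

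\subsection{Preliminaries}
There is an $a_0$ such that
\begin{equation}\label{StableEqn}
\int_\Sigma\left(|A|^2+\tfrac12\right)\psi^2\ee^{-f}\le\int_\Sigma|\nabla\psi|^2\ee^{-f}
\end{equation}
for all Lipschitz $\psi$ compactly supported in $\{f>a_0\}$. Otherwise there would be infinitely many unstable variations with disjoint supports.

By \cite{CZ,DX} and \cite[Lemma 7.10]{CMGen}, the entropy
$$
\Lambda=\sup_{z,\,s>0}\,(4\pi s)^{-3/2}\int_\Sigma\ee^{-|x-z|^2/4s}
$$
is finite. In particular $|\Sigma\cap B_r(z)|\le Cr^3$ for all balls. Self-shrinkers are connected, by the Frankel property \cite[Corollary C.4]{CCMS}. With $A=\nabla\nn$ one has the standard identities (cf. \cite{CMGen})
\begin{equation}\label{IdEqn}
\begin{gathered}
\nabla^2f=\tfrac12\mathrm{Id}-HA,\qquad \mathrm{Ric}+\nabla^2f=\tfrac12\mathrm{Id}-A^2,\qquad \Delta_ff=\tfrac32-f,\\
\nabla H=A\nabla f,\qquad LH=H,\qquad L(\vv\cdot\nn)=\tfrac12\,\vv\cdot\nn .
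\end{gathered}
\end{equation}
Each component of $\Sigma_a$ contains a local minimum of $f$, so it meets the compact set $\{f\le3/2\}$. We enlarge $a_0$ so that it is a regular value of $f$ and $\Sigma_a$ is connected for $a\ge a_0$.

\begin{lem}\label{LinearLem}
For each $k\ge0$ we have $|\nabla^kA|\le C_k(1+|x|)^{k+1}$.
\end{lem}
\begin{proof}
Suppose that $|x_j|\to\infty$ and $|A|(x_j)/|x_j|\to\infty$. Let $z_j\in\Sigma$ maximize $(|x_j|^{-1}-|z-x_j|)\,|A|(z)$, and dilate $\Sigma-z_j$ by $|A|(z_j)$. Since $|H|\le|x|/2$, a subsequence converges to a complete two-sided non-flat minimal immersion with at most cubic volume growth. It is stable by \eqref{StableEqn}. This contradicts \cite{SSY} and proves the case $k=0$. The other cases follow from Schauder estimates for \eqref{ShrinkerEqn} at the scale $(1+|x|)^{-1}$.
\end{proof}

\subsection{Short life of new handles}
\begin{proof}[Proof of Theorem \ref{TopThm}]
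We will choose $K$ large, and then a large regular value $a_1>a_0+1$ of $f$. It suffices to show that, for $a\ge a_1$, a class in $H^1(\Sigma_{a+K\log a})$ that vanishes on $\Sigma_{a_1}$ also vanishes on $\Sigma_a$. The theorem then follows by duality, with $g=\dim H^1(\Sigma_{a_1})$.

If this fails, there is a $b\in[a_1,a]$ such that the class vanishes on $\Sigma_b$ but not on $\Sigma_{b+1}$. Choose a regular value $d$ of $f$ with
$$
b+K\log b-2\le d\le b+K\log b-1 .
$$
We may assume $b+10\le d\le2b$. The class defines a flat real line bundle over $\{f\le d\}$. Over $\Sigma_b$ this bundle has a parallel unit section, which we denote by $1$. Let $h$ minimize
$$
E=\int_{\{f\le d\}}|\nabla h|^2\ee^{-f}
$$
among sections equal to $1$ on $\Sigma_{a_0}$. Then $\Delta_fh=0$ in $\{a_0<f<d\}$, the Neumann condition holds on $\{f=d\}$, and $|h|\le1$ by truncation. The constants below do not depend on $K$, $a_1$ or $b$.

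Comparison with a section that is cut off between the levels $b-1$ and $b-\frac12$ gives
\begin{equation}\label{EUpperEqn}
E\le b^C\ee^{-b}.
\end{equation}
Caccioppoli's inequality and $|h|\le1$ give
\begin{equation}\label{OuterEqn}
\int_{\{d-2\le f\le d\}}|\nabla h|^2\ee^{-f}\le b^C\ee^{-d}.
\end{equation}

Fix $\delta\in(0,\frac13)$ such that $f$ has no critical value in $[a_0,a_0+3\delta]$. On this collar, $1-h$ is a nonnegative $\Delta_f$-harmonic function that vanishes on $\{f=a_0\}$. Integration by parts shows that its weighted flux through $\{f=a_0\}$ equals $E$. Harnack's inequality and Hopf's lemma, applied on each component of the collar, give $1-h\le CE$ on $\{f=a_0+2\delta\}$. By the maximum principle the same bound holds on $\{f\le a_0+2\delta\}$. Hence
\begin{equation}\label{InnerEqn}
\int_{\{f\le a_0+\delta\}}|\nabla h|^2\ee^{-f}\le CE^2 .
\end{equation}
By \eqref{EUpperEqn}, also $h\ge\frac12$ on $\{f\le a_0+\delta\}$ if $a_1$ is large.

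The bundle is nontrivial over $\Sigma_{b+1}$, so $h$ has a zero there. Join this zero to $\{f=a_0+\delta\}$ by a path in $\{a_0+\delta\le f<b+1\}$. By Lemma \ref{LinearLem} and the volume bound, the path is covered by at most $b^C$ intrinsic balls of radius $cb^{-1/2}$. The doubled balls lie in $\{a_0<f<b+2\}$ and have bounded geometry at their own scale. On one of the balls, $|h|$ oscillates by at least $\frac12b^{-C}$. Interior estimates for $\Delta_fh=0$ on that ball yield, with a larger $C$,
\begin{equation}\label{ELowerEqn}
E\ge b^{-C}\ee^{-b}.
\end{equation}

Finally, Bochner's formula, Kato's inequality and \eqref{IdEqn} show that $L|\nabla h|\ge|\nabla h|$ weakly. Let $\eta$ be compactly supported in $\{a_0<f<d\}$. Taking $\psi=\eta|\nabla h|$ in \eqref{StableEqn} gives
$$
\int\eta^2|\nabla h|^2\ee^{-f}\le\int|\nabla\eta|^2|\nabla h|^2\ee^{-f}.
$$
Choose $\eta$ to be a function of $f$ that equals $1$ on $\{a_0+\delta\le f\le d-2\}$. Then \eqref{OuterEqn} and \eqref{InnerEqn} give
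$$
E\le CE^2+b^{C-K}\ee^{-b}.
$$
For large $K$ and $a_1$ this contradicts \eqref{EUpperEqn} and \eqref{ELowerEqn}.
\end{proof}

The genus of a disconnected surface will mean the sum of the genera of its components. We bound it by the following standard observation.

\begin{lem}\label{HalfLem}
Let $\Omega\subset\Sigma$ be a smooth compact domain, and let $S\subset\partial\Omega$ be a subsurface of genus $\gamma$. Then $H_1(S)\to H_1(\Omega)$ has rank at least $\gamma$.
\end{lem}
\begin{proof}
The intersection form is nondegenerate on a $2\gamma$-dimensional subspace of $H_1(S)$. It vanishes on any pair of classes that bound in $\Omega$. So the kernel meets this subspace in dimension at most $\gamma$.
\end{proof}

\section{Integral curvature estimate}
Let $Z=\{x\in\Sigma\colon|x\cdot\nn|\ge|x|/2\}$. Outside $Z$, the hypersurface is uniformly transverse to the spheres about the origin.

\begin{prop}\label{LocalProp}
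If $R=|p|$ is large and $R^{-1/2}\le s\le1$, then
$$
\int_{\Sigma\cap B_s(p)}|A|^2\le Cs+C\int_{\Sigma\cap B_{4s}(p)}H^2+CR^2\log R\,\,|Z\cap B_{4s}(p)| .
$$
\end{prop}
\begin{proof}
All balls in this proof are centered at $p$.

\emph{Step 1: random slices.} Let $\zeta\colon\Sigma\to[0,1]$ be smooth. For $|x|\ge1$ we take it to be a fixed function of $|x\cdot\nn|/|x|$ that vanishes off $Z$ and equals $1$ on $Z'=\{|x\cdot\nn|>\frac34|x|\}$. Put
$$
\Xi(x)=(\cos Rx_i,\ \sin Rx_i)_{i=1}^4\in\R^8,\qquad F=f+\zeta\,\xi\cdot\Xi ,
$$
where $\xi$ is uniformly distributed in a small fixed ball about $0\in\R^8$. We write $\mathbb E$ for the average over $\xi$. We have $|F-f|<1$, and $F=f$ off $Z$ where $|x|\ge1$.

Let $\chi\colon\R^4\to[0,1]$ be a standard cutoff function, supported in $B_{4s}$ and equal to $1$ on $B_{3s}$. Let $\ell=2K\log R+2$, and put $F_t=F-t\chi$ for $0\le t\le\ell$. By Lemma \ref{LinearLem} and $s\ge R^{-1/2}$, on $\Sigma\cap B_{4s}$ we have
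$$
|\nabla F_t|\le CR,\qquad|\nabla^2F_t|\le CR^2,\qquad|\nabla F_t|\ge R/4\ \text{ off }Z'.
$$
The differential of $R^{-1}\Xi$ is an isometry onto its image. So at each point of $Z'$, the random vector $\nabla F_t\in T_x\Sigma$ has probability density at most $CR^{-3}$. Consequently
\begin{equation}\label{InvGradEqn}
\mathbb E\,|\nabla F|^{-1}\le CR^{-1}\quad\text{on }\Sigma\cap B_{4s}.
\end{equation}
Moreover $|\det\nabla^2F_t|\le CR^6$, so the area formula (in the form of the Kac--Rice formula) gives
\begin{equation}\label{KacEqn}
\mathbb E\,\#\{x\in\Sigma\cap B_{4s}\colon\nabla F_t(x)=0\}\le CR^3\,|Z\cap B_{4s}| .
\end{equation}

\emph{Step 2: the genus of the slices.} The interval $I=\{a\colon|a-R^2/4|\le Rs\}$ contains $F(\Sigma\cap B_s)$. For $a\in I$ let $S_a=\{F=a\}$, and let $\gamma(a,\xi)$ be the genus of $S_a\cap B_{2s}$. Let $m(a,\xi)$ be the number of pairs $(x,t)$ with
\begin{equation}\label{EventEqn}
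\chi(x)>0,\qquad\nabla F_t(x)=0,\qquad F_t(x)=a-\ell .
\end{equation}
By Sard's theorem, for almost every $\xi$ the first two conditions cut out a smooth curve transversally. Along this curve, the differential of $(x,t)\mapsto F_t(x)$ is $-\chi\,dt$. It vanishes exactly where $\nabla^2F_t$ is degenerate. Integrating along the curve and using \eqref{KacEqn}, we get
\begin{equation}\label{CountEqn}
\mathbb E\int_Im\,da\le C\ell R^3\,|Z\cap B_{4s}| .
\end{equation}
Sard's theorem also shows that, for almost every $(a,\xi)$, both $a$ and $a-\ell$ are regular values of $F$, and every solution of \eqref{EventEqn} has $\nabla^2F_t$ nondegenerate and $0<t<\ell$.

For such $(a,\xi)$, consider the increasing family $\Omega_t=\{F_t\le a-\ell\}$ inside $\Omega=\{F\le a\}$. It changes by isotopy, except that one handle is attached at each solution of \eqref{EventEqn}. Hence $\dim H_1(\Omega_\ell,\Omega_0)\le m$. Since
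$$
\Omega_0\subset\Sigma_{a-\ell+1}\subset\Sigma_{a-1}\subset\Omega ,
$$
Theorem \ref{TopThm} shows that $H_1(\Omega_0)\to H_1(\Omega)$ has rank at most $g$. So $H_1(\Omega_\ell)\to H_1(\Omega)$ has rank at most $g+m$. The surface $S_a\cap B_{2s}$ lies in $\Omega_\ell\cap\partial\Omega$, and Lemma \ref{HalfLem} gives
\begin{equation}\label{GenusEqn}
\gamma\le g+m .
\end{equation}

\emph{Step 3: Gauss--Bonnet.} Let $A_S$ and $\HH_S$ be the second fundamental form and the mean curvature vector of $S_a$ in $\R^4$. Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{IlSing}, which holds in any codimension, gives
\begin{equation}\label{GBEqn}
\int_{S_a\cap B_s}|A_S|^2\le C\gamma+C\int_{S_a\cap B_{2s}}\left(|\HH_S|^2+s^{-2}\right).
\end{equation}
Up to sign, the two normal components of $A_S$ are the restrictions of $A$ and $\nabla^2F/|\nabla F|$ to $TS_a$. On $Z$ we use only $|A_S|\le CR^2/|\nabla F|$. Off $Z$ we have $F=f$ and $|H|\le|\nabla f|$, and \eqref{IdEqn} gives
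$$
|A|^2\le|A_S|^2+CR^{-2}|\nabla H|^2,\qquad|\HH_S|^2\le C\left(H^2+R^{-2}|\nabla H|^2+R^{-2}\right).
$$
Integrate \eqref{GBEqn} over $a\in I$, apply the coarea formula, divide by $R$, and average over $\xi$. The result is
\begin{multline*}
\int_{(\Sigma\setminus Z)\cap B_s}|A|^2\le\frac CR\,\mathbb E\int_I\gamma\,da+C\int_{\Sigma\cap B_{2s}}\left(H^2+R^{-2}|\nabla H|^2+s^{-2}\right)\\
+CR^3\int_{Z\cap B_{2s}}\mathbb E\,|\nabla F|^{-1}.
\end{multline*}
By Lemma \ref{LinearLem} and $LH=H$, we have $|\Delta H|\le CR|\nabla H|+CR^2|H|$. So
$$
\int_{\Sigma\cap B_{2s}}|\nabla H|^2\le CR^2\int_{\Sigma\cap B_{4s}}H^2 .
$$
The proposition now follows from \eqref{InvGradEqn}, \eqref{CountEqn}, \eqref{GenusEqn}, and the bound $|A|\le CR$ on $Z\cap B_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CurvThm}]
Put $y=x-\tau\vv$. By Lemma \ref{LinearLem} we may assume that $\tau$ is large, and the region $|y|\ge\tau^{1/4}$ contributes at most $C$. Cover the remaining region by balls $B_s(p)$ with $s=(10+10|p-\tau\vv|)^{-1}$, so that the balls $B_{4s}(p)$ have bounded overlap. On each $B_{4s}(p)$ the weight $\ee^{-|y|^2/4}$ varies by a bounded factor. There we also have $H^2\le\tau^2(\vv\cdot\nn)^2+|y|^2$, and $|\vv\cdot\nn|\ge\frac14$ on $Z$. Multiply the estimate of Proposition \ref{LocalProp} by the weight and sum.
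\end{proof}

\section{A minimum principle}\label{MinSec}
The aim of this section is the following proposition.

\begin{prop}\label{OneProp}
For each $\vv\in\Lk$ there is a sequence $\tau_j\to+\infty$ such that $\Sigma-\tau_j\vv$ converges as varifolds, with multiplicity one, to $\Gamma\times\R_\vv$ for some self-shrinker $\Gamma$ in $\vv^\perp$.
\end{prop}

\subsection{The graphical scale}
For a non-flat properly embedded hypersurface $M$ and $x\in M$, let $W(x)$ be the supremum of the radii $r$ such that $M\cap B_r(x)$ is connected and $|A|\le(100r)^{-1}$ on it. For $r<W(x)$, the set $M\cap B_r(x)$ is a single graph over $T_xM$ with gradient at most $\frac1{10}$.

Along a smooth flow, $W$ is positive and lower semicontinuous in space-time. Suppose the flow has entropy at most $\Lambda$. By pseudolocality \cite[Theorem 1.5]{INS} and local curvature estimates for graphs \cite[Chapter 3]{Ec}, if $W(z,s)=r$, then $W\ge cr$ on $B_{cr}(z)\times[s,s+c^2r^2]$. So any two points of the flow with $s\le t$ satisfy
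\begin{equation}\label{PseudoEqn}
W(z,s)\le C\left(W(x,t)+|x-z|+\sqrt{t-s}\right).
\end{equation}

Write $\square=\partial_t-\Delta$ for the heat operator along a mean curvature flow. Recall that $\square(|x|^2+6t)=0$. The next lemma is a two-point form of the inequality for the separation of sheets in \cite{BK}.

\begin{lem}\label{TwoLem}
Let $M_t$ and $M_t'$ be smooth local mean curvature flows in $\R^4$, defined for $t\le t_0$. Let $S$ be a smooth function on the first. Suppose that
$$
\log|x-x'|+S(x,t),\qquad x\in M_t,\ x'\in M'_t,\ t\le t_0,
$$
has a finite local minimum at $(x_0,x_0',t_0)$. Let $\theta\in[0,\pi/2]$ be the angle between the two tangent spaces there. Then at $(x_0,t_0)$,
$$
\square S+\frac{2\cos\theta}{1+\cos\theta}|\nabla S|^2\le0 .
$$
\end{lem}
\begin{proof}
Let $d=|x_0-x_0'|$ and $\omega=(x_0-x_0')/d$. The first-order conditions say that $\omega$ is normal to $M'_{t_0}$ and that $|\nabla S|=d^{-1}\sin\theta$. Choose orthonormal tangent frames with $e_1=e_1'$, $e_2=e_2'$ and $e_3\cdot e_3'=\cos\theta$.

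Take the time derivative of the function, and subtract the sum of its second derivatives along the pairs of geodesics with velocities $(e_i,e_i')$. The result is nonpositive. The terms containing mean curvature vectors cancel, which leaves
$$
0\ge\square S-\frac{|e_3-e_3'|^2-2(\omega\cdot e_3)^2}{d^2}=\square S+\frac{2\cos\theta\,(1-\cos\theta)}{d^2}.\qedhere
$$
\end{proof}

\begin{lem}\label{GapLem}
On $\Sigma$ we have $W(x)\ge c(1+|x|^2)^{-1}$.
\end{lem}
\begin{proof}
For large $\varrho$ let $\Psi(r)=\log(1+r)-4\log(\varrho-r)$, $0\le r<\varrho$. Then $\Psi'>0$ and $\Psi''\le(\Psi')^2/4$. The function $\log W+\Psi(|x|^2)$ attains its minimum over $\Sigma\cap\{|x|^2<\varrho\}$ at some point $x_0$.

Suppose that $|x_0|^2\ge6$ and that $|x_0|W(x_0)$ is very small. By Lemma \ref{LinearLem}, near $x_0$ the function $W$ is then the distance to the other local sheets of $\Sigma$. Let $x_0'$ realize this distance at $x_0$. The two sheets are disjoint and almost flat at the scale $W(x_0)$, so the angle between them is at most $\pi/3$. Apply Lemma \ref{TwoLem} to these sheets of $\sqrt{-t}\,\Sigma$, with $t_0=-1$ and $S=\Psi(|x|^2/|t|)-\frac12\log|t|$. We get
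$$
\tfrac12+\Psi'\,(|x_0|^2-6)+\left(\tfrac23(\Psi')^2-\Psi''\right)\big|\nabla|x|^2\big|^2\le0,
$$
which is absurd.

So $(1+|x_0|^2)W(x_0)\ge c$, and the minimum is at least $\log c-4\log\varrho$. Now let $\varrho\to\infty$.
\end{proof}

\subsection{Limits with bounded total curvature}
We use the following fact, which is established in the proof of \cite[Theorem 2]{IlSing}. It is proved there for $\kappa=\frac12$, and the proof for $\kappa=0$ is the same.

\smallskip
\emph{Let $\kappa\in\{0,\frac12\}$, and let $S_j$ be surfaces properly embedded in balls that exhaust $\R^3$. Suppose that their areas and the integrals $\int|A|^2$ are locally bounded, and that $\int|\HH+\kappa x^\perp|^2\to0$ on bounded sets. Then a subsequence converges to an integral varifold supported on a smooth properly embedded surface with $\HH+\kappa x^\perp=0$.}

\begin{lem}\label{LimitLem}
Let $\Sigma^j=w_j^{-1}(\Sigma-p_j)$, where $0<w_j\le1$, $|p_j|\to\infty$, and $\lambda_j=w_j|p_j|$ is bounded away from zero. Suppose that on each bounded set $\int_{\Sigma^j}|A|^2$ is bounded and
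$$
\int_{\Sigma^j}\lambda_j^2(\vv\cdot\nn)^2+|\HH+\kappa x^\perp|^2\to0 .
$$
Then any varifold limit of the $\Sigma^j$ is $\Gamma\times\R_\vv$, with locally constant integer multiplicity. Here $\Gamma\subset\vv^\perp$ is a smooth properly embedded surface with $\HH+\kappa x^\perp=0$.
\end{lem}
\begin{proof}
All statements in this proof refer to bounded sets. Let $u=\vv\cdot\nn$. By Lemma \ref{LinearLem} and \eqref{IdEqn}, $|A|\le C\lambda_j$ and $|\Delta u|\le C\lambda_j|\nabla u|+C\lambda_j^2|u|$. Caccioppoli's inequality then gives
$$
\int|A\vv^\top|^2=\int|\nabla u|^2\to0 .
$$
A point with $|u|\ge\frac12$ is the center of an intrinsic ball of radius $c\lambda_j^{-1}$ on which $|u|\ge\frac14$. So these points are covered by $C\lambda_j^3\int u^2$ balls of radius $C\lambda_j^{-1}$. Their heights $x\cdot\vv$ therefore form a set of measure at most $C\lambda_j^2\int u^2\to0$.

By the coarea formula and a diagonal argument, we can choose $h_j\in[0,1]$ so that the slices $S_j=\Sigma^j\cap\{x\cdot\vv=h_j\}$ have the following properties for large $j$. We have $|u|<\frac12$ on $S_j$, the integrals $\int_{S_j}(1+|A|^2)$ are bounded, and
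$$
\int_{S_j}u^2+|A\vv^\top|^2+|\HH+\kappa x^\perp|^2\to0 .
$$
The second fundamental form of $S_j$ in its hyperplane is the restriction of $A/|\vv^\top|$. Hence the fact quoted above applies to $S_j-h_j\vv$.

It remains to identify the limit of $\Sigma^j$. Let $\varphi\in C_c^\infty(\vv^\perp)$, extended to be constant along $\vv$. Then
$$
\operatorname{div}(\varphi\vv^\top)=-u\,(D\varphi\cdot\nn+\varphi H)\to0\quad\text{in }L^1 .
$$
So $\int\varphi|\vv^\top|$ has the same limit over all regular slices, uniformly for bounded heights. By the coarea formula, the limit of $\Sigma^j$ is the product of $\R_\vv$ and the limit of $S_j-h_j\vv$. The multiplicity is locally constant by the constancy theorem.
\end{proof}

\subsection{Gaussian potentials}
Fix $\vv\in\Lk$, and consider the flow $M_t=\sqrt{-t}\,\Sigma-\vv$ for $-1\le t<0$. We use the variables
$$
\sigma=-\log|t|,\qquad\tau=\ee^{\sigma/2},\qquad y=\tau x\in\Sigma-\tau\vv,\qquad w=\tau\,W(x,t).
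$$
They satisfy $|t|\,\square\sigma=1$ and $|t|\,\square|y|^2=|y|^2-6$. Put
$$
q=\left|\HH+\frac{x^\perp}{2|t|}\right|^2=\frac{(\vv\cdot\nn)^2}{4t^2},\qquad\rho(x,s)=(4\pi s)^{-3/2}\ee^{-|x|^2/4s}.
$$
Huisken's monotonicity formula \cite{Hu} gives
\begin{equation}\label{MonoEqn}
\int_{-1}^0\int_{M_t}\rho(x,|t|)\,q=\frac1{4(4\pi)^{3/2}}\int_0^\infty D(\ee^{\sigma/2})\,d\sigma\le\Lambda .
\end{equation}
Together with Theorem \ref{CurvThm}, this yields a constant $C_1$ such that, for all $T>0$,
\begin{equation}\label{BudgetEqn}
\int_{-1}^{-\ee^{-T}}\int_{M_t}\rho(x,|t|)\,|A|^2\le C_1(1+T).
\end{equation}

Let $\psi\ge0$ be a function on the flow that has polynomial growth in $x$, locally uniformly in $t$. Its \emph{potential} is
$$
U[\psi](x,t)=\int_{-1}^t\int_{M_s}\rho(x-z,t-s)\,\psi(z,s)\,dz\,ds .
$$
Along any mean curvature flow in $\R^4$,
$$
\square_{x,t}\,\rho(x-z,t-s)=\frac{|(x-z)^\perp|^2}{4(t-s)^2}\,\rho(x-z,t-s)\ge0 .
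$$
This inequality persists if the kernel is multiplied by a nonnegative nondecreasing function of $t-s$ that vanishes near $0$. So $U[\psi]$ is a \emph{supersolution}, by which we mean a locally uniform limit of smooth functions with $\square\ge0$. In particular, if $U$ is a supersolution and $S$ is smooth, then $U+S$ has no local minimum, with respect to earlier times, at a point where $\square S>0$.

As a function of $x$, the product $\rho(x,|t|)\rho(x-z,t-s)$ equals $\rho(z,|s|)$ times a translate of $\rho(\cdot,s')$ for some $s'>0$. Therefore
\begin{equation}\label{MeanEqn}
\int_{M_t}\rho(x,|t|)\,U[\psi]\le\Lambda\int_{-1}^t\int_{M_s}\rho(z,|s|)\,\psi .
\end{equation}

Let $\beta=\frac1{100}$. Given $\epsilon,Q>0$ and a smooth function $\phi$ with $\phi'\le\frac14$, put $U=U[\epsilon|A|^2+Qq]$ and
$$
\Phi=\min\left\{\log w+\beta|y|^2,\,-Q\right\}+\beta|y|^2+U-\phi(\sigma).
$$
By Lemma \ref{GapLem}, for every $T$ the function $\Phi$ attains its minimum over $\{0\le\sigma\le T\}$.

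\begin{prop}\label{MinProp}
For each $\epsilon>0$ there is a $Q$ such that, for all $\phi$ and $T$ as above, every minimum point of $\Phi$ satisfies $\log w+\beta|y|^2>-Q$.
\end{prop}
\begin{proof}
Suppose that for each $Q=j\in\mathbb N$ there is a minimum point $(x_j,t_j)$ with $w_j\le\ee^{-j-\beta|y_j|^2}$. Then $w_j(1+|y_j|)\to0$. Lemma \ref{GapLem} gives $\tau_j/(1+|y_j|)\to\infty$, so $(x_j,t_j)\to(0,0)$.

Put $S=U+\sigma/2+2\beta|y|^2-\phi(\sigma)$. Then $S-U$ is smooth, and
$$
|t|\,\square(S-U)\ge\tfrac14-12\beta>0 .
$$
Also $\log W+S\ge\Phi$, with equality at $(x_j,t_j)$.

Translate $(x_j,t_j)$ to the origin, and rescale parabolically so that $W(0,0)=1$. This gives flows $M^j_t$ on time intervals that exhaust $(-\infty,0]$. We keep the names $W$, $q$, $U$ and $S$, where $q$ scales like $|A|^2$, and we add a constant to $S$ so that $S(0,0)=0$. Then
\begin{equation}\label{LowerEqn}
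\log W+S\ge0\quad\text{for }t\le0 .
\end{equation}
Since $w_j(1+|y_j|)\to0$, we have $H^2\le2q+o(1)$ locally uniformly.

\emph{Step 1: the basic inequality.} Fix $s>0$. Let $U_s$ be the part of the potential $U$ that is generated by times in $[-s,0]$. Then $U-U_s$ is a nonnegative supersolution. So the function
$$
S-U_s+(|x|^2+6t)/s
$$
attains its minimum over $-s\le t\le0$, and does so at $t=-s$, where $U_s=0$. Comparing this minimum with the value at the origin and using \eqref{LowerEqn}, we obtain
\begin{equation}\label{KeyEqn}
\int_{-s}^0\int_{M^j_t}\rho(x,|t|)\left(\epsilon|A|^2+jq\right)\le6+\sup_{M^j_{-s}}\left(\log W-\frac{|x|^2}s\right).
\end{equation}
By \eqref{PseudoEqn}, $W\le C(1+|x|+\sqrt s)$ on $M^j_{-s}$. Hence the right side of \eqref{KeyEqn} is at most $C\log(2+s)$.

\emph{Step 2: a static limit.} By \eqref{KeyEqn}, on compact subsets of $\{t<0\}$ the space-time integrals of $q$ and $H^2$ tend to zero, and those of $|A|^2$ are bounded. After passing to a subsequence, $M^j_t$ therefore converges, locally uniformly in $t<0$, to a single stationary integral varifold $V$.

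The left side of \eqref{KeyEqn} is nonnegative. So for each $s\le1$ there is a point of $M^j_{-s}$ with $\log W-|x|^2/s\ge-7$. At this point $|x|\le C\sqrt s$ and $W\ge\ee^{-7}$. Taking $s$ small, we see that $0\in\operatorname{spt}V$ and that $V$ has multiplicity one near $0$.

Choose times $t_j'\in[-2,-1]$ such that, on bounded subsets of $M^j_{t_j'}$, the integrals of $|A|^2$ are bounded and those of $q$ tend to zero. These hypersurfaces have the form $\Sigma^j$ of Lemma \ref{LimitLem}, and on them
$$
q=\left(\tfrac14+o(1)\right)\lambda_j^2(\vv\cdot\nn)^2 .
$$
If $\lambda_j\to0$ along a subsequence, then their curvature tends to zero by Lemma \ref{LinearLem}, and $\operatorname{spt}V$ is a union of parallel hyperplanes. Otherwise Lemma \ref{LimitLem}, with $\kappa=0$, shows that $\operatorname{spt}V=\Gamma\times\R_\vv$ for a properly embedded minimal surface $\Gamma$.

In both cases, the component $P$ of $\operatorname{spt}V$ through $0$ is smooth and has multiplicity one. By White's local regularity theorem \cite{WhReg}, the convergence near $P$ is smooth, up to and including the time $t=0$.

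\emph{Step 3: $P$ is a hyperplane.} If not, then $P=N\times\R_\vv$ with $N$ non-flat. By the strong halfspace theorem \cite{HM}, $\Gamma=N$. We have
$$
\lim_{s\to\infty}\frac1{\log s}\int_{-s}^{-1}\int_P\rho(x,|t|)\,|A|^2=\frac1{4\pi}\int_N|A|^2>0 .
$$
So \eqref{KeyEqn} shows that $N$ has finite total curvature. Its ends are therefore graphs, over a common plane, of functions of at most logarithmic growth \cite{Sc}. There are at least two ends, by the monotonicity formula. It follows that $W\le C_N\log(2+|x|)$ on $P$.

Now let $j\to\infty$ in \eqref{KeyEqn}. We use the smooth convergence on bounded sets, and \eqref{PseudoEqn} for large $|x|$. For large $s$ we get
$$
\epsilon\int_{-s}^{-1}\int_P\rho(x,|t|)\,|A|^2\le\log\log s+C_N' .
$$
This contradicts the logarithmic growth of the left side.

\emph{Step 4: the nearest sheet.} For large $j$ and $-1\le t\le0$, the part of $M^j_t\cap B_4$ in a thin fixed slab about $P$ is a single graph $G_t$, which converges smoothly to $P$. Let $G_t'$ be the rest of $M^j_t\cap B_4$. For $x\in G_t\cap B_1$, the definition of $W$ gives
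$$
\min\{W(x,t),2\}=\min\{\operatorname{dist}(x,G_t'),2\}.
$$
In particular $\operatorname{dist}(0,G_0')=1$. By \eqref{LowerEqn}, for $(x,t)$ near the origin and $x'\in G'_t$, the function $\log|x-x'|+S(x,t)$ is nonnegative. It vanishes at some $(0,x_0',0)$ with $|x_0'|=1$.

Add to $S$ a small positive multiple of $|x|^2-t$, so that $\square(S-U)>0$ still holds near the origin. Then replace $U$ by a sufficiently close smooth function with $\square\ge0$. The resulting two-point function has a local minimum with $(x,t)$ near the origin and $|x'|<2$. At this minimum $\square S>0$, which contradicts Lemma \ref{TwoLem}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{OneProp}]
Let $\epsilon=(10\Lambda C_1)^{-1}$, and let $Q$ be given by Proposition \ref{MinProp}. Put
$$
J=\left\{i\in\mathbb N\colon\int_i^{i+1}D(\ee^{\sigma/2})\,d\sigma\le\frac1i\right\}.
$$
By \eqref{MonoEqn}, $\sum_{i\notin J}1/i<\infty$. So $J$ has density one in $\mathbb N$.

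For $i\in J$ there is a $\sigma\in[i,i+1]$ with $D(\tau)\le1/i$, and hence $D(\tau)\log\tau\le1$. By Theorem \ref{CurvThm}, Lemma \ref{LimitLem} applies to the corresponding translates $\Sigma-\tau\vv$, with $w_j=1$ and $\kappa=\frac12$. Their limits are nonzero, since $\Theta(\vv)\ge1$. Self-shrinkers are connected, so each limit is a constant multiple of some $\Gamma\times\R_\vv$. Tangent flows are self-similar, so any other choice of $\sigma\in[i,i+1]$ gives the same limits.

Suppose that all these multiplicities are at least $2$. Then, after discarding finitely many elements of $J$,
\begin{equation}\label{ThinEqn}
\log w+\beta|y|^2<-Q\quad\text{whenever } i\in J,\ \sigma\in[i,i+1]\text{ and }|y|^2\le31 .
\end{equation}
Choose a smooth function $\phi$ with $\phi(0)=0$ and $-7\beta\le\phi'\le\frac14$. We require that $\phi'=-7\beta$ outside $\bigcup_{i\in J}[i,i+1]$, and that $\phi(i+1)-\phi(i)\ge\frac18$ for $i\in J$. Then $\liminf_{T\to\infty}\phi(T)/T\ge\frac18$.

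Consider a minimum point of $\Phi$ over $\{0\le\sigma\le T\}$. By Proposition \ref{MinProp}, near this point
$$
\Phi=-Q+\beta|y|^2+U-\phi(\sigma).
$$
If $\sigma>0$ there, then $\beta(|y|^2-6)\le\phi'(\sigma)$, because $U$ is a supersolution. This forces $|y|^2\le31$ and $\sigma\in[i,i+1]$ for some $i\in J$. Then \eqref{ThinEqn} contradicts Proposition \ref{MinProp}.

So the minimum is attained at $\sigma=0$, and it is at least $-Q$. Hence $\phi(T)\le\beta|y|^2+U$ at every point with $\sigma=T$. Integrate this inequality against $\rho(x,|t|)$, whose integral over $M_t$ is at least $\Theta(\vv)\ge1$. By \eqref{MonoEqn}, \eqref{BudgetEqn} and \eqref{MeanEqn},
$$
\phi(T)\le C+\Lambda\epsilon C_1(1+T)+Q\Lambda^2=C+Q\Lambda^2+\frac{1+T}{10}.
$$
This is false for large $T$.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}\label{ProofSec}
We first record two consequences of the preceding sections.

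\begin{lem}\label{SumLem}
Let $\Sigma$ and $g$ be as in Theorem \ref{TopThm}, and let $\vv_1,\dots,\vv_k$ be distinct unit vectors. Suppose that $\tau_j\to+\infty$ and that, for each $i$, $\Sigma-\tau_j\vv_i\to\Gamma_i\times\R_{\vv_i}$ smoothly with multiplicity one. Then $\sum_i\operatorname{genus}(\Gamma_i)\le g$.
\end{lem}
\begin{proof}
Choose regular values $r_j\in[\tau_j,\tau_j+1]$ of $|x|$, and put $\Omega=\Sigma\cap\bar B_{r_j}$. For large $j$, given compact subsurfaces of the $\Gamma_i$ have disjoint copies in $\partial\Omega$. These copies can be deformed within $\Omega$ into $B_{r_j-1}$. Between the radii $r_j-1$ and $r_j$, the function $f$ changes by about $r_j/2\gg\log r_j$. Now apply Theorem \ref{TopThm} and Lemma \ref{HalfLem}.
\end{proof}

\begin{lem}\label{DensityLem}
Let $\Gamma$ be a self-shrinker in $\R^3$ of finite genus. Then $\sqrt{-t}\,\Gamma$ has Gaussian density less than $2$ at $(z,0)$ for every $z\ne0$.
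\end{lem}
\begin{proof}
We may assume that $\Gamma$ is not a plane, that $|z|=1$, and that the density is at least $1$. By Wang's theorem, $\Gamma\times\R$ has finite index (Remark \ref{MainRem}). Apply Proposition \ref{OneProp} to $\Gamma\times\R$ in the direction $z$. The limit is a smooth self-shrinker of multiplicity one that splits off two lines. So it is $\R^3$ or $\mathbb S^1\times\R^2$ \cite{AL}, and the density is $1$ or $\sqrt{2\pi/\ee}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
We may assume that $\Sigma$ is not a hyperplane. Let $g$ be given by Theorem \ref{TopThm}.

\emph{Item \eqref{Limits}.} Fix $\vv\in\Lk$. Let $\mathcal T$ be the set of limits of $\Sigma-\tau\vv$, as Radon measures, along sequences $\tau\to+\infty$. It is the lim1it set of a continuous precompact curve, so it is compact and connected. By \cite[Proposition 2.3]{Wa}, each element of $\mathcal T$ is $V\times\R_\vv$, where $V$ is an integral $2$-varifold in $\vv^\perp$ that satisfies \eqref{ShrinkerEqn}. (That proposition is stated for an end, and its proof applies unchanged to $\Sigma$.)

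Let $\mathcal T_0\subset\mathcal T$ consist of the limits that are smooth and have multiplicity one. For these the convergence is smooth \cite{WhReg}, so $V$ has genus at most $g$ by Lemma \ref{SumLem}. We must show that $\mathcal T_0=\mathcal T$.

By Proposition \ref{OneProp}, $\mathcal T_0$ is nonempty. It is closed, because self-shrinkers in $\R^3$ with bounded genus and area ratios form a compact set under smooth convergence with multiplicity one \cite{CMCpt}.

To see that $\mathcal T_0$ is open, let $V_i\times\R_\vv\in\mathcal T\setminus\mathcal T_0$ converge to $\Gamma\times\R_\vv\in\mathcal T_0$. By Allard's theorem, $V_i$ has density greater than $1$ at some point $z_i$, and $|z_i|\to\infty$.

We claim that this density is at least $2$. If not, the link of a tangent cone at $z_i$ is a geodesic net in which all densities are $1$ or $\frac32$. The net is not a single great circle, so it has a triple junction. Thus an iterated tangent cone of $V_i\times\R_\vv$ consists of three half-hyperplanes. On the other hand, by \eqref{MonoEqn}, $V_i\times\R_\vv$ is a limit of translates of $\Sigma$ with locally bounded $\int H^2$. By \cite{WhCyc}, the property of having no boundary mod $2$ passes to limits with locally bounded first variation. So it passes to $V_i\times\R_\vv$ and to its iterated tangent cones. This contradiction proves the claim.

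Thus $\sqrt{-t}\,V_i$ has Gaussian density at least $2$ at $(z_i/|z_i|,-|z_i|^{-2})$. A subsequence of these points converges to some $(z,0)$ with $|z|=1$. By upper semicontinuity, $\sqrt{-t}\,\Gamma$ has density at least $2$ there. This contradicts Lemma \ref{DensityLem}. Hence $\mathcal T_0=\mathcal T$.

\emph{Item \eqref{Types}.} Every $\Gamma$ that arises at $\vv$ has entropy $\Theta(\vv)$. If $\Theta(\vv)\le\sqrt{2\pi/\ee}$, then $\Gamma$ is a plane, a round sphere or a round cylinder \cite[Corollary 1.2]{BW}. The value of $\Theta(\vv)$ determines which. If $\Theta(\vv)>\sqrt{2\pi/\ee}$, then every such $\Gamma$ has positive genus, by Brendle's theorem \cite{Br}. By item \eqref{Limits} and Lemma \ref{SumLem}, this happens for at most $g$ vectors $\vv$.

\emph{Item \eqref{Cone}.} By the preceding paragraph, $\Lk_{\rm sing}=\{\Theta\ge4/\ee\}$, and this set is compact. At each point of the cone over it, at time $0$, all tangent flows to $\sqrt{-t}\,\Sigma$ are generated by smooth non-flat self-shrinkers. So they are neither static nor quasi-static, and they split off at most two lines. By White's stratification theorem \cite{WhStr}, this cone has Hausdorff dimension at most $2$. Hence $\dim\Lk_{\rm sing}\le1$.

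If $\Theta(\vv)=1$, then by \cite{WhReg} the flow $\sqrt{-t}\,\Sigma$ is a single smooth graph near $\vv$, up to and including time $0$. This proves the convergence statement, and shows that $\Lk$ is smooth near $\vv$.

Conversely, suppose that $\Lk$ is a $C^1$ surface near $\vv$, with tangent plane $\Pi\subset\vv^\perp$. Let $\Gamma$ be as in item \eqref{Limits}. By upper semicontinuity of the Gaussian density, $\Pi$ lies in the asymptotic cone of $\Gamma$. By \cite{Wa}, the link of that cone is a finite union of smooth closed curves and points, one for each end. These are disjoint by Lemma \ref{DensityLem}. So one end of $\Gamma$ is smoothly asymptotic to $\Pi$. A self-shrinker with a conical end is determined by the cone of that end \cite{WaCone}. Hence $\Gamma=\Pi$ and $\Theta(\vv)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
Condition (1) gives $|A|\le C|x|^{-1}$, so it implies (2) and (3) by Remark \ref{MainRem}. Under (2), each limit $\Gamma$ has $H=0$ and is therefore a plane. So, by item \eqref{Cone} of Theorem \ref{MainThm}, either (2) or (3) forces $\Lk_{\rm sing}=\emptyset$, and (1) follows.
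\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} U. Abresch and J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986), 175--196.
\bibitem{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem{BW} J. Bernstein and L. Wang, \emph{A topological property of asymptotically conical self-shrinkers of small entropy}, Duke Math. J. 166 (2017), 403--435.
\bibitem{Br} S. Brendle, \emph{Embedded self-similar shrinkers of genus $0$}, Ann. of Math. (2) 183 (2016), 715--728.
\bibitem{CSZ} H.-D. Cao, Y. Shen and S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. 4 (1997), 637--644.
\bibitem{CZ} X. Cheng and D. Zhou, \emph{Volume estimate about shrinkers}, Proc. Amer. Math. Soc. 141 (2013), 687--696.
\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024), 121--220.
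\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic low-entropy initial data II}, arXiv:2309.03856.
\bibitem{CMGen} T.H. Colding and W.P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. (2) 175 (2012), 755--833.
\bibitem{CMCpt} T.H. Colding and W.P. Minicozzi II, \emph{Smooth compactness of self-shrinkers}, Comment. Math. Helv. 87 (2012), 463--475.
\bibitem{DX} Q. Ding and Y.L. Xin, \emph{Volume growth, eigenvalue and compactness for self-shrinkers}, Asian J. Math. 17 (2013), 443--456.
\bibitem{Ec} K. Ecker, Regularity Theory for Mean Curvature Flow, Birkh\"auser, Boston, 2004.
\bibitem{HW} Y. Han and Z. Wang, \emph{Singularities of mean curvature flow with bounded total curvature II: multiplicity one}, arXiv:2611.29956.
\bibitem{HM} D. Hoffman and W.H. Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. 101 (1990), 373--377.
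\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
\bibitem{IlSing} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, 1995, arXiv:2601.21133.
\bibitem{IlLec} T. Ilmanen, \emph{Lectures on mean curvature flow and related equations}, 1995, arXiv:2601.21952.
\bibitem{INS} T. Ilmanen, A. Neves and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019), 39--89.
\bibitem{IRS} D. Impera, M. Rimoldi and A. Savo, \emph{Index and first Betti number of $f$-minimal hypersurfaces and self-shrinkers}, Rev. Mat. Iberoam. 36 (2020), 817--840.
\bibitem{Sc} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. 18 (1983), 791--809.
\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975), 275--288.
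\bibitem{SW} A. Sun and Z. Wang, \emph{Compactness of self-shrinkers in $\R^3$ with fixed genus}, Adv. Math. 367 (2020), 107110.
\bibitem{WaCone} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014), 613--638.
\bibitem{Wa} L. Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.
\bibitem{WhStr} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.
\bibitem{WhSize} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000), 665--695.
\bibitem{WhReg} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) 161 (2005), 1487--1519.
\bibitem{WhCyc} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.
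\end{thebibliography}
\end{document}
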